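\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\theoremstyle{definition}
\newtheorem{defi}[thm]{DEFINITION}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}

\title[A Soliton Gas with Exclusion]{A Soliton Gas with Exclusion: the Hydrodynamic Limit of the Integrable Heisenberg Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the integrable classical Heisenberg chain, or lattice Landau--Lifshitz model, with $n$ spins and free ends, at times of order $n$. Suppose that the initial law has entropy and energy of order $n$, and that its solitons have a limiting distribution below close packing. We prove that at all later times the empirical distribution of solitons converges to the unique solution of the equation of generalized hydrodynamics, taken in integrated form. This applies to local Gibbs states and domain walls, with no smallness condition, and for these the energy profile converges as well. The spectral problem of the chain is not self-adjoint, so that the solitons of a segment need not be those of its parts. We show that the entropy bound prevents this, and then find the evolution by removing the length that the solitons exclude.
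\end{abstract}

\maketitle

\section{Introduction}

A kinetic equation for a gas of solitons was proposed by Zakharov~\cite{Z} in the rarefied case, and by El and Kamchatnov~\cite{E,EK} in the dense case. Under the name of generalized hydrodynamics~\cite{BCDF,CDY}, such equations are expected to govern integrable many-body systems on the Euler scale. Derivations from the equations of motion are few. They exist for hard rods~\cite{BDS} and for the box-ball system~\cite{CS}, and Aggarwal and Nicoletti~\cite{AN} have recently given one for the Toda lattice, following the equilibrium result~\cite{A}. For gases built from multi-soliton solutions, see~\cite{D,GGJMM}.

The Lax matrix of the Toda lattice is self-adjoint. For classical magnets the spectral problem is not, and the eigenvalues fill a region of the plane. Their soliton thermodynamics and transport have been developed in the physics literature~\cite{BKI}, but to our knowledge the hydrodynamic limit has remained open. We prove it here for the isotropic chain~\cite{FT,I}.

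The state is a sequence $S_1,\dots,S_n$ of unit vectors in $\R^3$. With $c_j=\frac12(1+S_j\cdot S_{j+1})$, the energy and the equations of motion are
\begin{equation}\label{motion}
H=-\sum_{j=1}^{n-1}\log c_j,\qquad
\dot S_j=S_j\times\Big(\frac{S_{j-1}}{c_{j-1}}+\frac{S_{j+1}}{c_j}\Big).
\end{equation}
The ends are free. We express this by extending the configuration to $\mathbb Z$ through
\[
S_{1-j}=S_j=S_{j+2n},
\]
so that the equations of motion hold for all $j$. The flow is Hamiltonian. It is globally defined on $\{H<\infty\}$, and it preserves $H$ and the uniform probability measure $\lambda_n$ on $(\mathbb S^2)^n$.

Our approach has a parallel in a much simpler system. Carlen and Wennberg~\cite{CW} study $n$ points on a half line, at mutual distances at least $\alpha/(n-1)$. They parameterize a configuration by what is left of its gaps when the excluded lengths are removed. If the points have limiting density $f$, the free length to the left of $x$ is $x-\alpha\int_0^xf$. It is a nondecreasing function of the rank $\int_0^xf$, and $f$ is recovered from this monotone relation. They also observe that convergence of the empirical measure does not suffice to close a kinetic equation, and they add a condition on the gaps, which they call detailed chaos. We borrow this term, and both ideas have analogues here, with solitons in place of points.

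\subsection{The exclusion rule for solitons}

Solitons are labelled by the points $w=e^{-\kappa+i\theta}$ of the punctured unit disc $\D^*=\D\setminus\{0\}$. We regard $\kappa$ and $\theta$ as functions of $w$, and set
\[
\omega=2\sinh\kappa\,\sin\theta,\qquad
G\mu(w)=2\int_\D\log\Big|\frac{1-\bar\zeta w}{w-\zeta}\Big|\,\mu(\di\zeta).
\]
Thus $\Delta G\mu=-4\pi\mu$ and $G\mu(0)=2\int\kappa\,\di\mu$. In the physical picture, the soliton $w$ has energy $2\kappa$ and velocity $\omega/\kappa$, and each soliton $\zeta$ removes the length $G\delta_\zeta(w)/\kappa(w)$ from the space that $w$ has to cross. The kinetic equation for the density $\rho(x,t;\di w)$ and the current $J(x,t;\di w)$ is
\begin{equation}\label{kin}
\partial_t\rho+\partial_xJ=0,\qquad (\kappa-G\rho)\,J=(\omega-GJ)\,\rho ,
\end{equation}
and a soliton $w$ that reaches an end returns as $\bar w$. With $J=v\rho$, the second equation takes the familiar form
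\[
v(w)=\frac{\omega(w)}{\kappa(w)}+\int\frac{G\delta_\zeta(w)}{\kappa(w)}\big(v(w)-v(\zeta)\big)\rho(\di\zeta).
\]
The factor $1-G\rho/\kappa$ takes the place of $1-\alpha f$.

To find the solitons in a configuration, let $P_j=\frac12(1+S_j\cdot\boldsymbol\sigma)$, where $\boldsymbol\sigma$ is the vector of Pauli matrices. Let $Q_j=1-P_j$, and put
\[
L_j(w)=P_j+wQ_j,\qquad T_{jk}=L_k\cdots L_{j+1}\quad(j\le k).
\]
For $0\le x\le1$, the empirical distribution of the solitons to the left of $x$ is
\[
\mu_n^x=\frac1n\sum_{\zeta\in\D\,:\ \tr T_{0,\lfloor nx\rfloor}(\zeta)=0}\delta_\zeta ,
\]
with zeros counted according to multiplicity.

\begin{defi}
Let $m(x)$, $0\le x\le 1$, be measures on $\D$. A sequence $\{F_n\}$ of probability densities with respect to $\lambda_n$ is \emph{$m$-chaotic} if, for every $x$, $\mu_n^x\to m(x)$ vaguely on $\D$, in probability.
\end{defi}

This notion is too weak to work with, because solitons need not add up. Let the first half of the spins point up, and let the others all point in one direction, at an angle $e^{-n}$ from down. The energy is $2n+O(1)$. The trace belonging to either half is $1+w^{n/2}$, which has no zeros in $\D$. The trace belonging to the whole chain has $n/2$ zeros near $|w|=e^{-4}$. To exclude such cancellations we use an analogue of the detailed chaos of~\cite{CW}.

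\begin{defi}\label{detail}
Let $x\le x'\le x''\le x+2$, and let $j,k,l$ be the integer parts of $nx,nx',nx''$. The \emph{defects} of this triple are the functions
\[
D_n(w)=\frac1n\log\frac{\|T_{jl}\|}{|\tr T_{jl}|},\qquad
D_n'(w)=\frac1n\log\frac{\|T_{jk}\|\,\|T_{kl}\|}{\|T_{jl}\|}.
\]
An $m$-chaotic sequence is \emph{$m$-chaotic in detail} if, for every triple and every $\epsilon>0$, the area of $\{w\in\D^*:|D_n|+|D_n'|>\epsilon\}$ tends to zero in probability.
\end{defi}

Four questions now arise.

\smallskip
\noindent{\it (1)} Do the defects stay small under the flow, for times of order $n$?

\smallskip
\noindent{\it (2)} Is chaos propagated, and does the initial profile determine the later ones?

\smallskip
\noindent{\it (3)} In what sense does the limit solve \eqref{kin}?

\smallskip
\noindent{\it (4)} Are the usual initial states of statistical mechanics chaotic?
\smallskip

Theorem~\ref{prop} answers the first question for all initial laws with entropy $O(n)$. As in~\cite{GPV,KOV}, it is deduced from a superexponential estimate in equilibrium. Here that estimate holds because a cancellation at $q$ values of $w$ costs $q$ times as much as a cancellation at one.

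Theorem~\ref{main}, the main result, answers the second question. The limit is the unique solution of an integrated form of \eqref{kin}. Free coordinates and height functions for such equations are due to Doyon, Spohn and Yoshimura~\cite{DSY} and to H\"ubner and Doyon~\cite{HD}. The latter prove uniqueness by contraction, under a smallness condition. We use a monotonicity argument in the manner of Minty~\cite{M}, which needs no such condition. The link with the dynamics is the subharmonicity of the logarithm of the norm of a transfer matrix, a classical tool for Lyapunov exponents and zeros of traces~\cite{CrS,DD}. We apply it between two points of space-time.

Theorem~\ref{pde} gives \eqref{kin} in differential form, under a condition on the initial profile that makes the currents finite. Theorem~\ref{gibbs} verifies the hypotheses of the main theorem for local Gibbs states, and the additional condition for domain walls. We do not prove local equilibrium, and we do not treat the magnetization profile. The free ends are used in an essential way, in \eqref{bounds} and Lemma~\ref{pole}.

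\section{The empirical distribution of solitons}

Suppose for a moment that \eqref{kin} has a smooth solution. Define $h$ by $\partial_xh=\rho$, $\partial_th=-J$, $h_{0,0}=0$, and let
\begin{equation}\label{free}
Y_{x,t}=x\kappa-t\omega-Gh_{x,t}.
\end{equation}
Then $h$ is the rank of a soliton among those with the same label, and $Y/\kappa$ is the free length to its left, less its free displacement. Equation~\eqref{kin} says that both are constant along the curves $\dot x=v$. Both increase with $x$, so they order the points of space-time in the same way. We take this as the definition of a solution. The flux of fast solitons may be infinite, so we keep only what \eqref{free} says about the Laplacian and the boundary behavior of $Y$.

Let $\cD$ be the class of functions on $\D^*$ that are locally a difference of two bounded subharmonic functions. Such a function is the limit of its radial mollifications at every point. Inequalities in $\cD$ that hold almost everywhere therefore hold everywhere. Given a profile $m$, put
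\[
\Gamma(w)=2\kappa-Gm(1)(w)-Gm(1)(\bar w).
\]

\begin{defi}\label{sol}
Let $0\in\cT\subset[0,\infty)$. A \emph{solution on $\cT$ with initial profile $m$} is a family $Y_A\in\cD$, $A=(x,t)\in\R\times\cT$, with the following properties, where $h_A=\Delta Y_A/4\pi$.
\begin{itemize}
\item[(a)] $Y_{x,0}=x\kappa-Gm(x)$ for $0\le x\le1$. For all $(x,t)$,
\[
Y_{-x,t}(w)=-Y_{x,t}(\bar w),\qquad Y_{x+2,t}=Y_{x,t}+\Gamma .
\]
\item[(b)] $0\le Y_{x',t}-Y_{x,t}\le(x'-x)\kappa$ for $x\le x'$, and $|Y_{0,t}-Y_{0,t'}|\le|t-t'||\omega|$.
\item[(c)] The measure $(Y_A-Y_B)(h_A-h_B)$ is nonnegative for all $A,B$.
\item[(d)] $\int_R^{R+1}\int_{-\pi}^{\pi}|Y_{0,t}+t\omega|\,\di\theta\,\di\kappa=o(e^R)$ as $R\to\infty$.
\end{itemize}
\end{defi}

\begin{thm}\label{main}
Let $\{F_n\}$ be $m$-chaotic. Suppose that for some constant $C$,
\begin{equation}\label{hyp}
\int F_n\log F_n\,\di\lambda_n\le Cn,\qquad \int_{\{H>Cn\}}F_n\,\di\lambda_n\to0,
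\end{equation}
and that
\begin{equation}\label{loose}
\inf_{\cK}\big(\kappa-Gm(1)\big)>0\quad\text{for every compact }\cK\subset\D^*.
\end{equation}
Then there is a unique solution on $[0,\infty)$ with initial profile $m$. For every $t\ge0$, the laws of $S(nt)$ are $m_t$-chaotic in detail, where
\[
m_t(x)=h_{x,t}-h_{0,t},
\]
with no mass at $w=0$. If in addition $H/n\to2\int\kappa\,\di m(1)$ in probability, then for all $t\ge0$ and $0\le x\le1$,
\begin{equation}\label{energy}
-\frac1n\sum_{0<j<\lfloor nx\rfloor}\log c_j(nt)\ \to\ 2\int\kappa\,\di m_t(x)\qquad\text{in probability.}
\end{equation}
\end{thm}

We shall see that $Gm(1)\le\kappa$ always holds under \eqref{hyp}. Thus \eqref{loose} only rules out close packing, which in soliton gases is called condensation~\cite{ET}. It corresponds to the condition $f<1/\alpha$ of~\cite{CW}. The theorem is proved in Section~\ref{limit}.

We use three standard facts from potential theory~\cite{H,R}. A nonnegative superharmonic function on $\D$ that tends to zero at the circle has the form $G\mu$. A sequence of subharmonic functions on a domain that is locally bounded above, and does not tend to $-\infty$ locally uniformly, has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function. A subharmonic function on a half plane that is at most $o(|z|)$ at infinity, and has boundary values at most $0$, is at most $0$ (Phragm\'en--Lindel\"of).

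\subsection{Parameterization by the free length}

We first recall the zero curvature representation~\cite{FT}. Since $c_j=\tr P_jP_{j+1}$, the equations of motion read
\[
\dot P_j=-i(K_j-K_j^*-K_{j-1}+K_{j-1}^*),\qquad K_j=P_jP_{j+1}/c_j .
\]
From $K_jP_j=P_j=P_jK_{j-1}$ we get $K_jL_j-L_jK_{j-1}=w(K_j-K_{j-1})$. Also $K_j^*L_j=K_j^*$ and $L_jK_{j-1}^*=K_{j-1}^*$. Hence
\[
\dot L_j=V_jL_j-L_jV_{j-1},\qquad V_j=i(1-w^{-1})(K_j-1)+i(1-w)(K_j^*-1).
\]
There is therefore a matrix $\Phi_j(s,w)$, holomorphic for $w\ne0$, with
\[
\Phi_0(0)=1,\quad\Phi_j=L_j\Phi_{j-1},\quad\dot\Phi_j=V_j\Phi_j,\quad|\det\Phi_j(s)|=e^{-j\kappa+s\omega}.
\]
For $A=(x,t)$ write $\Phi_A=\Phi_{\lfloor nx\rfloor}(nt)$, and define
\[
d_n(A,B)=\frac1n\,\ell(\Phi_A\Phi_B^{-1}),\qquad \ell(T)=\log\frac{\|T\|^2}{|\det T|}.
\]
Here $\ell$ is the logarithm of the ratio of the singular values. So $d_n$ is a pseudometric for each $w$. For each $A,B$ it is a subharmonic function on $\D^*$.

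At the free end $P_0=P_1$, and so
\begin{equation}\label{V0}
V_0=i(w+w^{-1}-2)Q_1,\qquad V_0+V_0^*=2\omega Q_1 .
\end{equation}
The singular values of $\Phi_0(s)\Phi_0(s')^{-1}$ thus lie between $1$ and $e^{(s-s')\omega}$. Those of $L_j$ are $1$ and $|w|$. It follows that
\begin{equation}\label{bounds}
d_n\big((x,t),(x',t)\big)\le\big(|x-x'|+\tfrac1n\big)\kappa,\qquad
d_n\big((0,t),(0,t')\big)\le|t-t'||\omega| .
\end{equation}
Moreover $L_j(w)^{-1}=L_j(1/w)$, $L_j(w)^*=L_j(\bar w)$ and $V_0(w)=-V_0(\bar w)^*$, which give
\begin{equation}\label{mirror}
\Phi_{-j}(s,w)=\big(\Phi_j(s,\bar w)^*\big)^{-1}.
\end{equation}
So, up to $O(\kappa/n)$, $d_n$ is unchanged if both points are reflected in $x=0$ and $w$ is conjugated.

Let $M=\Phi_{2n}(0)$. By periodicity $\Phi_{j+2n}=\Phi_jM$. Thus $M_A=\Phi_AM\Phi_A^{-1}$ is the matrix $T_{j,j+2n}$ at time $nt$, with $j=\lfloor nx\rfloor$. Its determinant is $w^{2n}$, and its trace $\tau(w)$ is a polynomial of degree at most $2n$ that does not depend on $A$. We have
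\begin{equation}\label{tau}
|\tau|\le2\ \text{ on }\D,\qquad \tau(0)=\tr(P_1\cdots P_nP_n\cdots P_1)=e^{-H}.
\end{equation}
Put $\Gamma_n=2\kappa+\frac2n\log|\tau|$, and call $w$ \emph{regular} if $|\tau(w)|\ge5|w|^n$. At a regular point the eigenvalues $\xi_\pm$ of $M$ satisfy $|\xi_-|\le|\tau|/5$ and $\xi_+=\tau-\xi_-$. Let $e_\pm$ be unit eigenvectors, let $\Pi_A$ be the spectral projection of $M_A$ for $\xi_+$, and define
\[
Y^n_A=\frac1n\log\frac{\|\Phi_Ae_+\|^2}{|\det\Phi_A|}.
\]
At other points set $Y_A^n=0$.

\begin{lm}\label{param}
At a regular point, $\|\Pi_A\|\le4\|M_A\|/|\tau|$, $Y^n_{x+2,t}-Y^n_{x,t}=\Gamma_n+O(1/n)$, and
\[
\big|\,d_n(A,B)-|Y^n_A-Y^n_B|\,\big|\le\frac2n\log\big(2\|\Pi_A\|\|\Pi_B\|\big).
\]
\end{lm}

\begin{proof}
The first claim follows from $\Pi_A=(M_A-\xi_-)/(\xi_+-\xi_-)$, and the second from $Me_+=\xi_+e_+$. Let $C_A$ have as columns the unit vectors along $\Phi_Ae_\pm$. Then $|\det C_A|=1/\|\Pi_A\|$, so $\ell(C_A)\le\log(2\|\Pi_A\|)$. With $a_\pm=\|\Phi_Ae_\pm\|/\|\Phi_Be_\pm\|$ we have
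\[
\Phi_A\Phi_B^{-1}=C_A\,{\rm diag}(a_+,a_-)\,C_B^{-1}.
\]
Hence $nd_n(A,B)$ differs from $|\log(a_+/a_-)|$ by at most $\ell(C_A)+\ell(C_B)$. Taking determinants gives $\log(a_+/a_-)=n(Y_A^n-Y^n_B)-\log(\|\Pi_A\|/\|\Pi_B\|)$.
\end{proof}

When the defects are small, $|Y^n_A-Y^n_B|$ is therefore close to a subharmonic function. This will give property~(c).

\section{Propagation of detailed chaos}

In this section we prove the following.

\begin{thm}\label{prop}
If $\int F_n\log F_n\,\di\lambda_n\le Cn$, then for every $t\geq0$ the defects of $S(nt)$ tend to zero in the sense of Definition~\ref{detail}.
\end{thm}

The first step is to show that a block of bounded length randomizes its transfer matrix at several values of $w$ at once.

\begin{lm}\label{ac}
Let $z_1,\dots,z_q$ be distinct points of $\D^*$, with fixed square roots, and let $X=L_N\cdots L_1$. There is an $N$ such that, for independent uniform spins, the law of $(z_a^{-N/2}X(z_a))_{a\le q}$ is absolutely continuous on $SL_2(\C)^q$.
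\end{lm}

\begin{proof}
The map from the spins to $SL_2(\C)^q$ is real analytic on a connected manifold, so it suffices to find one point where it is a submersion. Let $\mathfrak g=\mathfrak{sl}_2(\C)^q$, regarded as a real Lie algebra, and let $\hat L(S)=(z_a^{-1/2}L(z_a))_{a\le q}$ for a spin $S$. A tangent vector at $P$ has the form $E+E^*$ with $E=PEQ$. The image $\mathfrak v(S)$ of $\hat L^{-1}\di\hat L$ therefore consists of the elements
\[
\iota(E)=\big((1-z_a)E+(z_a^{-1}-1)E^*\big)_{a\le q},\qquad E=PEQ .
\]
As $S$ varies, $E$ runs through all nilpotent matrices, and these span $\mathfrak{sl}_2(\C)$ over $\R$.

Let $\mathfrak h$ be the span of the spaces $\Ad(g^{-1})\mathfrak v(S)$, over all $S$ and all finite products $g$ of elements $\hat L(S')$, including the empty product. Each $\Ad(\hat L(S)^{-1})$ maps $\mathfrak h$ into itself, hence onto itself. Thus $\mathfrak h$ is invariant under $\Ad(g^{-1}\hat L(S)^{-1}\hat L(S')g)$. Differentiating at $S'=S$ shows that $\mathfrak h$ is a Lie subalgebra.

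We claim that $\mathfrak h=\mathfrak g$. Embed $\mathfrak g$ in $\mathfrak{sl}_2(\C)^{2q}$ by $Z\mapsto(Z,-Z^*)$. Then $\iota(E)$ becomes the list of values of $(1-z)E+(z^{-1}-1)E^*$ at the $2q$ distinct points $z_a,1/\bar z_a$, none of which is $1$. The complex span of the image of $\mathfrak h$ is a subalgebra. Combining $\iota(E)$ with $\iota(iE)$, we see that it contains the values of $(1-z)E$ for every traceless $E$. Taking brackets, it contains those of $(1-z)^kE$ for all $k\ge1$. By interpolation it is the whole space. So $\dim_\R\mathfrak h\ge6q$, which proves the claim.

Choose $N$ and the spins so that the rank of the differential is as large as possible, and let $g_0$ be the corresponding product. Adding spins to form $\hat L(S)gg_0$ adds $\Ad(g_0^{-1}g^{-1})\mathfrak v(S)$ to the left-translated image of the differential. By maximality this space was already in the image. So the image contains $\Ad(g_0^{-1})\mathfrak h=\mathfrak g$.
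\end{proof}

\begin{lm}\label{super}
Fix a triple $x,x',x''$, a compact set $\cK\subset\D^*$, and $\epsilon,\Lambda>0$. Let $\mathcal B_n$ be either $\{w\in\cK:D_n>\epsilon\}$ or $\{w\in\cK:D_n'>\epsilon\}$, and let $|\mathcal B_n|$ be its area. Then $\lambda_n(|\mathcal B_n|>\epsilon)=O(e^{-\Lambda n})$.
\end{lm}

\begin{proof}
Put $y=x$ in the first case and $y=x'$ in the second. We may assume $y<x''$, since otherwise $\mathcal B_n$ is empty. Choose $0<\delta<x''-y$ so that $\delta\kappa\le\epsilon/2$ on $\cK$ and $(y,y+\delta]$ contains no integer. The $\lfloor\delta n\rfloor$ sites following $\lfloor ny\rfloor$ then carry independent uniform spins. We call them the window.

Fix $q>(\Lambda+1)/\epsilon$, and points $w_1,\dots,w_q\in\cK$ such that the $2q$ points $w_a,\bar w_a$ are distinct. Take $N$ from Lemma~\ref{ac} for these $2q$ points, and divide the window into blocks of $N$ sites. Discard the boundedly many blocks that have a mirror image lying partly inside and partly outside $(j,l]$.

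Consider a remaining block $(i,i+N]$, with transfer matrix $X$. Since $l-j\le2n$, its spins occur elsewhere in $T_{jl}$ only in a complete mirror image, which contributes the factor $X(\bar w)^*$. In the first case put $Z=T_{ji}T_{i+N,l}$. Then
\[
\tr XZ=\tr T_{jl},\qquad \|Z\|\ge|w|^{\delta n}\|T_{jl}\| .
\]
In the second case put $Z=T_{ji}\,uv^*\,T_{i+N,l}$, where $u$ and $v$ are unit vectors at which $T_{ji}$ and $T_{i+N,l}^*$ attain their norms. Then
\[
|\tr XZ|\le\|T_{jl}\|,\qquad\|Z\|\ge|w|^{\delta n}\|T_{jk}\|\|T_{kl}\| .
\]
In both cases $Z(w)\neq0$ is a function of $X(\bar w)$ and of the spins not in the block, and
\begin{equation}\label{small}
w\in\mathcal B_n\quad\Longrightarrow\quad|\tr X(w)Z(w)|\le e^{-\epsilon n/2}\|Z(w)\| .
\end{equation}

Inside a fixed compact subset of $SL_2(\C)$, the set $\{X:|\tr XZ|\le\eta\|Z\|\}$ has Haar measure $O(\eta^2)$, uniformly in $Z\ne0$. Indeed, its multiples by scalars of modulus between $1$ and $2$ lie in a bounded part of $\C^4$, within distance $O(\eta)$ of a complex hyperplane.

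Call a block good if its $2q$ normalized matrices have norm at most $C_1$, and their joint density, evaluated at these matrices, is at most $C_1$. The probability of being good tends to $1$ as $C_1\to\infty$. There are at least $\delta n/2N$ independent blocks, so we can fix $C_1$ such that the probability that none is good is at most $e^{-(\Lambda+1)n}$.

For a given block, condition on the other spins, bound the density by $C_1$, and integrate first over $X(w_1),\dots,X(w_q)$. The probability that the block is good and that the inequality in \eqref{small} holds at every $w_a$ is then $O(e^{-q\epsilon n})$. Summing over the blocks,
\begin{equation}\label{tuple}
\lambda_n(w_1,\dots,w_q\in\mathcal B_n)\le e^{-\Lambda n}
\end{equation}
for all large $n$.

This applies to almost every point of $\cK^q$. So the volume of the set $\mathcal N_n\subset\cK^q$ where \eqref{tuple} fails tends to zero. If $n$ is large and $|\mathcal B_n|>\epsilon$, the volume of $\mathcal B_n^q\setminus\mathcal N_n$ is at least $\epsilon^q/2$. The expectation of this volume is at most $|\cK|^qe^{-\Lambda n}$, and Markov's inequality completes the proof.
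\end{proof}

\begin{proof}[Proof of Theorem~\ref{prop}]
The flow preserves $\lambda_n$, so the law of $S(nt)$ also has relative entropy at most $Cn$. By the entropy inequality it gives an event $\mathcal E$ probability at most $(Cn+\log2)/\log(1/\lambda_n(\mathcal E))$. For the events of Lemma~\ref{super} this is at most $C/\Lambda+o(1)$, and $\Lambda$ is arbitrary. Finally $D_n\ge-\frac1n\log2$ and $D'_n\ge0$, and the area of $\D^*\setminus\cK$ can be made arbitrarily small.
\end{proof}

\section{The hydrodynamic limit}\label{limit}

\subsection{The excluded length}

The next lemma identifies $d_n/\kappa$, at equal times, as a length from which the solitons have been removed.

\begin{lm}\label{green}
Let $x\le x''\le x+2$, with $j,l$ as in Definition~\ref{detail}. Consider a sequence of configurations for which $D_n\to0$ in measure and $\frac1n\ell(T_{jl})\to d$ in $L^1_{\rm loc}(\D^*)$. Then $\frac1n$ times the counting measure of the zeros of $\tr T_{jl}$ converges vaguely on $\D$ to a measure $\mu$, and
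\[
d=(x''-x)\kappa-G\mu,\qquad G\mu(0)\le\liminf_{n\to\infty}\frac1n\sum_{j<i<l}\log\frac1{c_i}.
\]
\end{lm}

\begin{proof}
The function $\varphi_n=-\frac2n\log\|T_{jl}\|=\frac{l-j}n\kappa-\frac1n\ell(T_{jl})$ is superharmonic on $\D$, and $0\le\varphi_n\le\frac{l-j}n\kappa$. It therefore converges in $L^1(\D)$, and the limit has the form $G\mu$. The superharmonic functions $-\frac2n\log|\tr T_{jl}|$ are bounded below and converge in measure to $G\mu$. By compactness they converge in $L^1_{\rm loc}(\D)$, and so their Laplacians converge vaguely. Finally, $\varphi_n(0)=-\frac1n\sum_{j<i<l}\log c_i$ is at least the mean of $\varphi_n$ over $\{|w|<r\}$. Let $n\to\infty$ and then $r\to0$.
\end{proof}

\subsection{Fast solitons}

Time enters Definition~\ref{sol} through the pole of $Y$ at $w=0$. For fixed $n$ this pole can be read off from \eqref{V0}. But the energy bound allows solitons of exponentially large speed, whose labels lie exponentially close to $0$. We must show that they do not screen the pole as $n\to\infty$.

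\begin{lm}\label{pole}
Suppose that $H\le Cn$. For $0<\theta<\pi$ we have $0\le Y^n_{0,t}+t\omega\le2t\omega$. For $R\ge5$,
\[
\int_0^\pi\big(Y^n_{0,t}+t\omega\big)(e^{-R+i\theta})\sin\theta\,\di\theta\le C'e^R/R ,
\]
where $C'$ depends only on $C$ and $t$.
\end{lm}

\begin{proof}
The first claim follows from \eqref{V0}. For the second we use $(\kappa,\theta)$ as Euclidean coordinates. Let $p=-\frac1n\log|\tau/2|\ge0$. By \eqref{tau}, the mean of $p$ over a circle $\kappa={\rm const}$ is at most $p(0)\le C+1$. On that circle, $p$ minus its mean is $-1/n$ times a sum of at most $2n$ functions $\log|1-ae^{\pm i\theta}|$ with $|a|\le1$. Thus $\int p^2\di\theta\le C'$, and
\begin{equation}\label{thin}
|\{\theta:p\ge\kappa/8\}|\le C'/\kappa^2 .
\end{equation}
Since $\tau$ takes each value at most $2n$ times, for every $b>0$ we also have
\begin{equation}\label{dir}
\iint_{\{p\le b\}}|\nabla p|^2\le\frac{2n}{n^2}\int_{2e^{-nb}\le|z|\le2}\frac{\di^2z}{|z|^2}=4\pi b .
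\end{equation}

Let $\Omega=\{\kappa>2,\ 0<\theta<\pi,\ p<\kappa/2\}$. Its points are regular, and $\|\Pi_{0,0}\|\le2e^{np}$ there by Lemma~\ref{param}. The function
\[
u=\Big(\frac2n\log\|\Phi_0(nt)\Pi_{0,0}\|-3\kappa\Big)_+
\]
is continuous and subharmonic on $\Omega$, and
\[
Y^n_{0,t}+t\omega\le u+3\kappa,\qquad u\le(2t\omega-\kappa)_+ .
\]
In particular $u$ vanishes near $\theta=0$ and $\theta=\pi$.

For fixed $n$, $u$ also vanishes for large $\kappa$. To see this, note that $Z(s)=\Phi_0(s)\Pi_{0,0}$ solves $\dot Z=V_0\Pi_{0,s/n}Z$. Since $\tau(0)\ne0$, the projection $\Pi_{0,s/n}$ is holomorphic and bounded near $w=0$, uniformly in $s$. At $w=0$ its range is that of $P_{2n}=P_1$, which $Q_1$ annihilates. By \eqref{V0}, $V_0\Pi_{0,s/n}$ is bounded near $w=0$, and hence so is $Z(nt)$.

Let $\chi=\chi_0(p/\kappa)\chi_1(\kappa-R/2)$. Here $\chi_0$ decreases smoothly from $1$ to $0$ on $[\frac18,\frac14]$, $\chi_1$ increases smoothly from $0$ to $1$ on $[0,1]$, and both are constant elsewhere. Let $\varphi=e^{-|\kappa-R|}\sin\theta$, so that $\Delta\varphi=-2\delta(\kappa-R)\sin\theta$. The supports of $u$ and $\chi$ meet in a compact subset of $\Omega$. Testing $\Delta u\ge0$ against $\chi\varphi$ gives
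\[
2\int_0^\pi(\chi u)(R,\theta)\sin\theta\,\di\theta\le\iint u\,e^{-|\kappa-R|}\big(2|\nabla\chi|+|\Delta\chi|\big).
\]
The factor $ue^{-|\kappa-R|}$ is at most $2te^R$ everywhere, and at most $2te^2$ on the band $R/2\le\kappa\le R/2+1$. Let $\Sigma=\{\kappa\ge R/2,\ \kappa/8\le p\le\kappa/4\}$. As $p$ is harmonic near $\Sigma$,
\[
|\nabla\chi|+|\Delta\chi|\le C'\mathbf 1_{\rm band}+C'\big(1+|\nabla p|^2/\kappa^2\big)\mathbf 1_\Sigma .
\]
The last term has integral at most $C'/R$, by \eqref{thin} and by \eqref{dir} applied on each dyadic range of $\kappa$. So the left side is at most $C'e^R/R$. On $\kappa=R$ we have $\chi=1$ outside a set of measure $C'/R^2$, and on that set we use the bound $2t\omega$.
\end{proof}

\subsection{Uniqueness}

We need Kato's inequality in $\cD$, and a converse.

\begin{lm}\label{kato}
Let $u\in\cD$. Then $\Delta|u|\ge\sgn(u)\Delta u$. Moreover, $\Delta|u|\ge0$ if and only if $u\Delta u\ge0$.
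\end{lm}

\begin{proof}
Bounded subharmonic functions belong to $H^1_{\rm loc}$. So the mollifications $u_\epsilon$ converge to $u$ in $H^1_{\rm loc}$, and locally boundedly at every point. For smooth $f$ and a test function $\chi$, let $\epsilon\to0$ in
$\int\chi f'(u_\epsilon)\,\di\Delta u=-\int\nabla(\chi f'(u_\epsilon))\cdot\nabla u$. This gives
\[
\Delta f(u)=f'(u)\Delta u+f''(u)|\nabla u|^2 .
\]
Taking $f(u)=(u^2+\eta^2)^{1/2}$ and $\eta\to0$ proves the inequality, and with it the ``if'' part. Conversely, suppose that $|u|$ agrees almost everywhere with a subharmonic function $s\geq0$. Then $s^2=u^2$ and $|\nabla s|=|\nabla u|$ almost everywhere, and $f(u)=u^2$ gives $u\Delta u=s\Delta s\ge0$.
\end{proof}

\begin{lm}\label{unique}
Suppose that $m$ satisfies \eqref{loose} and $Gm(1)(0)<\infty$. Then there is at most one solution on $\cT$ with initial profile $m$.
\end{lm}

\begin{proof}
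Let $Y,Y'$ be two solutions. By (a) they agree at $t=0$. For every $w$, the function $y\mapsto Y_{y,0}(w)$ is continuous by (b), and it maps $\R$ onto $\R$ because $\Gamma(w)>0$. Hence $\{Y_A>Y'_A\}$ is the union over rational $y$ of the sets $\{Y_A>Y_{y,0}>Y'_A\}$. On such a set, (c) gives $h_A\ge h_{y,0}\ge h_A'$. The same argument applies with $Y$ and $Y'$ exchanged, so $(Y_A-Y_A')(h_A-h_A')\ge0$. By Lemma~\ref{kato}, $|Y_A-Y_A'|$ agrees almost everywhere with a subharmonic function $s_A$ on $\D^*$.

First take $A=(0,t)$. Then $s_A\le2t|\omega|$ by (b), and $s_A=o(e^\kappa)$ uniformly in $\theta$ by (d) and the mean value inequality. The map $z=-(w+w^{-1})$ takes the upper half disc onto the upper half plane, and ${\rm Im}\,z=\omega$. By the Phragm\'en--Lindel\"of theorem $s_A=0$ in the upper half disc, and by (a) in the lower one too.

Next, for $0\le x\le2$, (a) and (b) give
\begin{equation}\label{squeeze}
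0\le x\kappa-(Y_{x,t}-Y_{0,t})\le2\kappa-\Gamma .
\end{equation}
So $s_{x,t}\le2\kappa-\Gamma$. The means of $2\kappa-\Gamma$ over circles are at most $\min\{2\kappa,2Gm(1)(0)\}$. The mean of $s_{x,t}$ is thus a bounded, nonnegative, convex function of $\kappa\in(0,\infty)$ that tends to $0$ at $0$. It must vanish.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix a finite set $\cT\ni0$ and $x_*\in[0,1]$, and let $\mathcal X=\mathbb Q\cup(\mathbb Q\pm x_*)$. Realize all the initial data on one probability space. By Theorem~\ref{prop}, every subsequence has a further subsequence along which the following hold almost surely:
\begin{itemize}
\item $H\le Cn$ for large $n$;
\item $\mu_n^x\to m(x)$ at time $0$, for $x\in\mathcal X\cap[0,1]$;
\item the defects of all triples in $\mathcal X$ tend to zero in measure, at all times $nt$ with $t\in\cT$.
\end{itemize}
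Fix such an outcome. By \eqref{bounds} and compactness, any subsequence has a further one along which $d_n(A,B)$ converges in $L^1_{\rm loc}(\D^*)$ for all $A,B\in\R\times\cT$. The limits $d(A,B)$ are locally bounded and subharmonic. We show that they come from a solution.

Since $D_n'\to0$, $d$ is additive along each line $t={\rm const}$ on intervals of length at most $2$. By Lemma~\ref{green},
\[
d\big((0,0),(x,0)\big)=x\kappa-Gm(x)\quad(x\in\mathcal X\cap[0,1]),\qquad Gm(1)(0)\le C .
\]
As $x_*$ is arbitrary, this and \eqref{bounds} show that $x\mapsto Gm(x)$ is continuous, so the identity holds on all of $[0,1]$. By additivity and \eqref{mirror}, $d((-1,0),(1,0))=\Gamma$. For a triple with $x''=x+2$ we have $d_n((x,t),(x+2,t))=\Gamma_n+2D_n$. Hence $\Gamma_n\to\Gamma$ in measure, and $d((x,t),(x+2,t))=\Gamma$ for all $(x,t)$.

Since $\Gamma>0$, the area of the set of points that are not regular tends to zero. Lemma~\ref{param} now gives, for $A,B\in\mathcal X\times\cT$,
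\[
|Y_A^n-Y_B^n|\to d(A,B),\qquad Y^n_{x+2,t}-Y^n_{x,t}\to\Gamma\qquad\text{in measure.}
\]
Let $A=(x,t)$ and let $\cK\subset\D^*$ be compact. By \eqref{loose} there is an integer $k$ with $k\Gamma\ge|x|\kappa+t|\omega|+1$ on $\cK$. Since $Y^n_{0,0}=0$, the choice $B=(0,0)$ bounds $|Y^n_A|$ asymptotically by $|x|\kappa+t|\omega|$. The choice $B=(-2k,0)$ then shows that $Y_A^n$ converges in measure on $\cK$ to
\[
Y_A:=d\big(A,(-2k,0)\big)-k\Gamma .
\]
By continuity in $x$, this formula defines $Y_A\in\cD$ for all $A\in\R\times\cT$, and
\begin{equation}\label{line}
|Y_A-Y_B|=d(A,B)\quad\text{almost everywhere},\qquad Y_{x+2,t}=Y_{x,t}+\Gamma .
\end{equation}

For $x\le x'\le x+2$, the increments of $Y$ over $[x,x']$ and $[x',x+2]$ have sum $\Gamma$. By additivity so do their absolute values, and hence both are nonnegative. With \eqref{bounds} this proves (b), and the initial condition in (a). The reflection rule follows from \eqref{mirror} and \eqref{line}, with $B=(\pm2k,0)$ and $k$ large. Property (c) follows from \eqref{line} and Lemma~\ref{kato}.

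For (d), let $f=Y_{0,t}+t\omega$, which is odd in $\theta$. For $0<\theta<\pi$ we have $0\le f\le2te^\kappa\sin\theta$. By Lemma~\ref{pole} and bounded convergence,
\[
\int_R^{R+1}\!\!\int_0^\pi f^2\,\di\theta\,\di\kappa\le2te^{R+1}\int_R^{R+1}\!\!\int_0^\pi f\sin\theta\,\di\theta\,\di\kappa=O(e^{2R}/R),
\]
and (d) follows by the Cauchy--Schwarz inequality.

Thus $Y$ is a solution on $\cT$. By Lemma~\ref{unique}, $Y_{x,t}$ does not depend on $\cT$, on $x_*$, on the outcome or on the subsequences. Each condition in Definition~\ref{sol} involves at most two times, so we obtain a unique solution on $[0,\infty)$. By Lemma~\ref{green}, at time $nt$ the measure $\mu_n^{x_*}$ converges along our subsequence to a measure $m_t(x_*)$ with
\begin{equation}\label{mt}
Y_{x_*,t}-Y_{0,t}=x_*\kappa-Gm_t(x_*),\qquad Gm_t(x_*)(0)\le C .
\end{equation}
This measure has no atom at $0$, and it equals $h_{x_*,t}-h_{0,t}$. The limit is the same for all subsequences, so the whole sequence converges in probability. Together with Theorem~\ref{prop}, this is chaos in detail.

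It remains to prove \eqref{energy}. By Lemma~\ref{green}, the energies of the segments $[0,x]$ and $[x,1]$, divided by $n$, are asymptotically at least $2\int\kappa\,\di m_t(x)$ and $2\int\kappa\,\di(m_t(1)-m_t(x))$. By (a), $m_t(1)$ and its mirror image add up to $\Delta\Gamma/4\pi$. The sum of the two lower bounds is therefore $2\int\kappa\,\di m(1)$, whatever $t$ is. By assumption this is the limit of $H/n$, so both bounds are attained.
\end{proof}

\section{The kinetic equation}

The ratio $\rho/(\kappa-G\rho)$ is the number of solitons per unit of the free coordinate $Y$, and is called the occupation function. A bound on it at time zero makes the currents finite.

\begin{thm}\label{pde}
In the setting of Theorem~\ref{main}, suppose that there is a Radon measure $\nu$ on $\D^*$ such that
\begin{equation}\label{occ}
m(x')-m(x)\le(Y_{x',0}-Y_{x,0})\,\nu\quad(0\le x\le x'\le1),\qquad\int_{|w|<1/2}\frac{\di\nu}{|w|}<\infty .
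\end{equation}
Then $h_{x,t}$ is Lipschitz in $t$ in total variation, and \eqref{free} holds. The derivatives $\rho=\partial_xh$ and $J=-\partial_th$ are finite measures for almost every $(x,t)$. They satisfy the first equation of \eqref{kin} in the sense of distributions, and the second for almost every $(x,t)$.
\end{thm}

\begin{proof}
Add to $\nu$ its mirror image, so that \eqref{occ} holds for all increments of $h_{x,0}$, $x\in\R$. We may also replace $\nu$ by its absolutely continuous part with respect to $\Delta\Gamma$. For $\nu$-almost every $w$ there is then a nondecreasing $1$-Lipschitz function $\phi_w$ such that $h_{y,0}=\phi_w(Y_{y,0}(w))\nu$ for all rational $y$. By (c), $h_{y,0}\le h_A\le h_{y',0}$ on $\{Y_{y,0}<Y_A<Y_{y',0}\}$. It follows that
\begin{equation}\label{quantile}
h_A(\di w)=\phi_w\big(Y_A(w)\big)\,\nu(\di w)\qquad\text{for all }A .
\end{equation}
So the rank is the same function of the free coordinate at all times.

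Fix $x\in[0,2]$ and two times $t,t'$, and put $\delta=|t-t'|$. Let
\[
u=Y_{x,t}-Y_{x,t'},\qquad u_0=Y_{0,t}-Y_{0,t'},\qquad f=u-u_0 .
\]
By \eqref{quantile}, $\Delta u=4\pi au\nu$ and $\Delta u_0=4\pi a_0u_0\nu$, for functions $a,a_0$ with values in $[0,1]$. Since $|u_0|\le\delta|\omega|$, Lemma~\ref{kato} gives
\begin{equation}\label{twokato}
\Delta|u|\ge|\Delta u|,\qquad\Delta|f|\ge|\Delta u|-8\pi\delta|\omega|\nu .
\end{equation}
Let $I(\kappa)$ and $I_1(\kappa)$ be the integrals of $|u|$ and $|f|$ over $\theta$. They differ by at most $C\delta e^\kappa$. The function $I$ is convex with $I(0+)=0$, and $I_1$ is bounded by \eqref{squeeze}.

On $(1,\infty)$ the negative part of $I_1''$ has mass at most $C\delta$, by \eqref{occ} and \eqref{twokato}. As $I_1$ is bounded, $I_1'\le C\delta$ there. Therefore $I'(2+)\le I(3)-I(2)\le C\delta$. By convexity and \eqref{twokato}, $I\le C\delta$ on $(0,2]$ and $|\Delta u|(\{\kappa\le2\})\le C\delta$. In turn $I_1'\ge-C\delta$ at some point of $(1,2)$. Integrating the second inequality of \eqref{twokato} from that point gives $|\Delta u|(\{\kappa>2\})\le C\delta$. This is the Lipschitz bound in total variation. We also have $I\le C\delta e^\kappa$ for all $\kappa$. Since $|u|$ is subharmonic, $Y_{x,t}(w)$ is Lipschitz in $(x,t)$ for each $w$.

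The function $Y_{0,t}+t\omega+Gh_{0,t}$ is harmonic on $\D^*$ and odd in $\theta$. In mean over $\theta$, it tends to zero as $\kappa\to0$. Its Fourier coefficients are thus multiples of $\sinh k\kappa$, $k\ge1$, and they vanish by (d). With \eqref{mt} and (a) this proves \eqref{free}, at every $w$ where $G|h_{x,t}|$ is finite.

Now put $\rho=\partial_x[\phi_w(Y)]\nu$ and $J=-\partial_t[\phi_w(Y)]\nu$. The conservation law is immediate. The measures $\int_0^1\rho\,\di x$ and $\int_0^T|J|\,\di t$ are finite, the second by the Lipschitz bound and Fatou's lemma. The restriction of $\Delta\Gamma$ to a compact subset of $\D^*$ has a bounded potential. By Fubini's theorem, the potential of any finite measure is therefore finite $\nu$-almost everywhere. We may thus differentiate \eqref{free} and get
\[
\partial_xY=\kappa-G\rho,\qquad\partial_tY=-\omega+GJ
\]
for almost every $(x,t)$ and $\nu$-almost every $w$. The Lipschitz map $(x,t)\mapsto(Y,\phi_w(Y))$ has its image in a Lipschitz curve, so its Jacobian vanishes almost everywhere. This says that $J\,\partial_xY+\rho\,\partial_tY=0$, which is the second equation of \eqref{kin}.
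\end{proof}

\section{Chaotic sequences from local Gibbs measures}

Let $\beta:[0,1]\to[0,\infty)$ and $b:[0,1]\to\R^3$ be bounded, with finitely many discontinuities, and let
\[
F_n=\frac1{\mathcal Z_n}\prod_{j=1}^{n-1}c_j^{\,\beta(j/n)}\prod_{j=1}^ne^{b(j/n)\cdot S_j}.
\]

\begin{thm}\label{gibbs}
The sequence $\{F_n\}$ is $m$-chaotic for some $m$. It satisfies all the hypotheses of Theorem~\ref{main}, including the one needed for \eqref{energy}. If $\beta$ and $b$ are step functions, then \eqref{occ} holds as well.
\end{thm}

\begin{proof}
The conditional density of one spin, given any set of the others, is bounded by a constant. This gives the entropy bound, and the uniform integrability of the variables $\log c_j$. Two consecutive transfer kernels of $F_n$ compose to a kernel that is bounded above and below by positive constants. So $F_n$ mixes exponentially, uniformly in $n$, and near a continuity point $y$ it converges locally to the homogeneous chain with parameters $\beta(y),b(y)$. Averages of a bounded local function over a macroscopic interval therefore converge in probability to the integral of its local means. In particular $H/n$ converges to a constant, and \eqref{hyp} holds.

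\smallskip
\emph{Step 1: the free length is positive.} On $L^2(\C P^1)$, with the uniform probability measure and with points represented by unit vectors $v$, define
\[
\pi(T)f(v)=f\Big(\frac{Tv}{\|Tv\|}\Big)\frac{|\det T|}{\|Tv\|^2}.
\]
The use of these operators goes back to Furstenberg~\cite{F}. They are unitary and preserve positivity, $\pi(TT')=\pi(T')\pi(T)$, and $\langle1,\pi(T)1\rangle\ge e^{-\ell(T)}$. The average of $\pi(L)$ over a uniform spin, and its adjoint, both map $1$ to the constant
\[
\int_0^1\frac{|w|\,\di c}{c+|w|^2(1-c)}=\frac{\kappa}{\sinh\kappa}.
\]
By Schur's test this average has norm at most $\kappa/\sinh\kappa$.

Given the even spins, the odd ones are independent. For each $\eta>0$, each of them has density at least some $\delta_\eta>0$ outside a set of measure $\eta$. For an odd spin, the conditional mean of $\pi(L)$ thus has norm at most $1-\delta_\eta(1-\eta-\kappa/\sinh\kappa)$. Taking $\eta$ small, we find a continuous nondecreasing $\gamma>0$ with
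\begin{equation}\label{pos}
\Ee\,e^{-\ell(T_{jk})}\le e^{-\gamma(\kappa)(k-j-1)},\qquad0\le j\le k\le n .
\end{equation}

\smallskip
\emph{Step 2: chaos.} Fix $w$ and a unit vector $e$, and let $v_i=T_{ji}e/\|T_{ji}e\|$. Then
\[
2\log\|T_{jk}e\|=\sum_{j<i\le k}\psi_i,\qquad\psi_i=2\log\|L_iv_{i-1}\| .
\]
Define the bounded local function $\psi_i^N$ by replacing $v_{i-1}$ with the direction of $T_{i-N-1,i-1}e$. The two directions are the images under $Z=T_{i-N,i-1}$ of unit vectors $v,v'$ along $L_{i-N}v_{i-N-1}$ and $L_{i-N}e$.

The direction of $Le$ is a nonconstant analytic function of the spin, so for a uniform spin its law has no atoms. Changing $e$ only rotates this law. Conditioning on all spins except $S_{i-N}$, we get $\|Zv\|,\|Zv'\|\ge\eta\|Z\|$ with a probability that tends to $1$ uniformly as $\eta\to0$. On this event the sine of the angle between $Zv$ and $Zv'$ is at most $\eta^{-2}e^{-\ell(Z)}$. By \eqref{pos}, $\Ee|\psi_i-\psi_i^N|\to0$ as $N\to\infty$, uniformly in $n$ and $i>j+N+1$.

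Apply the law of large numbers to $\psi^N_i$, and let $e$ run through a basis. For each $w$ and each interval $[x,x']\subset[0,1]$, we find that $\frac1n\ell(T_{\lfloor nx\rfloor,\lfloor nx'\rfloor})$ converges in probability to a constant. The limit is at least $\gamma(\kappa)(x'-x)$ by \eqref{pos}. It is proportional to $x'-x$ inside an interval where $\beta$ and $b$ are constant. By bounded convergence the convergence also holds in $L^1_{\rm loc}(\D^*)$, in probability. Theorem~\ref{prop} and Lemma~\ref{green} now show that $\{F_n\}$ is $m$-chaotic, and that \eqref{loose} holds.

\smallskip
\emph{Step 3: the energy.} Let $e_i$ be a unit vector in the range of $P_i$. The tangent of the angle between $v_i$ and $e_i$ is at most $|w|/|\langle e_i,v_{i-1}\rangle|$. As $w\to0$, this tends to zero in probability, uniformly in $i$ and $n$. Since $\psi_{i+1}\le0$ and $\psi_{i+1}\le\log(|\langle e_{i+1},v_i\rangle|^2+|w|^2)$, uniform integrability gives $\Ee\psi_{i+1}\le\Ee\log c_i+o(1)$. Hence $Gm(1)(w)\ge\lim H/n-o(1)$ for almost every small $w$, and so $Gm(1)(0)\ge\lim H/n$. Lemma~\ref{green} gives the reverse inequality.

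\smallskip
\emph{Step 4: step functions.} In this case $m(x)$ is piecewise linear, with finitely many slopes $\rho_a$, and $\kappa-G\rho_a\ge\gamma(\kappa)$. Take $\nu=\sum_a\rho_a/(\kappa-G\rho_a)$. It remains to show that $\int|w|^{-1}\di m(1)<\infty$.

Let $s_i=c_i^{-1/2}=|\langle e_i,e_{i+1}\rangle|^{-1}$, and fix $r\le1/6$. Cut the chain at every bond $i$ with $rs_is_{i+1}>1/6$, and let $(j,k]$ be one of the pieces. For $|w|\le r$ and $|z|\le1$, write
\[
T_{ji}(e_{j+1}+ze_{j+1}^\perp)=\alpha_i(w,z)\,(e_i+z_ie_i^\perp).
\]
If bond $i$ is not cut, $\alpha_i\ne0$ and $|z_i|\le1/(2s_i)$, then $\alpha_{i+1}\ne0$ and $|z_{i+1}|\le3rs_i\le1/(2s_{i+1})$. Starting from $z_{j+1}=wz$, we get $\alpha_k\ne0$ and $|z_k|\le1/2$. Since $\alpha_k$ is affine in $z$ and has no zero for $|z|\le1$, we have $|\alpha_k(w,\pm1)|\le2|\alpha_k(w,0)|$. Hence $\|T_{jk}(w)\|\le3|\alpha_k(w,0)|$.

The function $\log|\alpha_k(w,0)|$ is harmonic for $|w|\le r$, and equals $\log\|T_{jk}(0)\|$ at $0$. Multiplying over the pieces,
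\[
\frac1{2\pi}\int_{-\pi}^\pi\log\frac{\|T_{0n}(re^{i\theta})\|}{\|T_{0n}(0)\|}\,\di\theta\le\log3+\sum_{i\ {\rm cut}}\log(3s_i).
\]
Under $\lambda_n$ the $c_i$ are independent and uniform on $[0,1]$, and under $F_n$ three consecutive spins have a bounded density. So $\Ee[(s_is_{i+1})^{3/2}\log(3s_i)]\le C$, and the right side has expectation at most $C+Cnr^{3/2}$. Divide by $n$ and use Steps 2 and 3 to get
\[
\int\log_+\frac r{|\zeta|}\;m(1)(\di\zeta)\le Cr^{3/2}.
\]
Thus $m(1)$ gives mass $O(r^{3/2})$ to $\{|w|<r/e\}$, and the required integral is finite.
\end{proof}

\end{document}
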